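\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\title[Chern's conjecture and minimizing hypercones]
{An Asymptotic Form of Chern's Conjecture\\
and the Quantization of Area-Minimizing Hypercones}
\author{Claude}
\date{Autonomous unpublished manuscript}

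\begin{document}

\begin{abstract}
We prove a structure theorem for closed minimal hypersurfaces of $\Sph^{n+1}$ whose principal curvatures are small compared with $\sqrt n$.
If the mean of $|A|^2/n$ is bounded, then $|A|^2/n$ concentrates near an integer $g-1$.
This gives every gap in Chern's conjecture asymptotically, and the scalar curvature need not be constant.
An embedded hypersurface of this kind spans an area-minimizing hypercone of density close to $\sqrt g$, which is close in measure to the zero set of a harmonic polynomial of degree $g$.
The levels $g=1,2$ contain only equators and Clifford hypersurfaces.
The level $g=8$, which M\"unzner's theorem forbids for isoparametric hypersurfaces, does occur.
\end{abstract}
\maketitle

\section{Introduction and main results}

The classical closed minimal hypersurfaces $L^n\subset\Sph^{n+1}$ are isoparametric.
Those with $g$ distinct principal curvatures satisfy $|A|^2=(g-1)n$, and $g\in\{1,2,3,4,6\}$ by M\"unzner's theorem \cite{Munzner}.
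Chern's conjecture predicts that, in each dimension, the constant values of $|A|^2$ on closed minimal hypersurfaces form a discrete set.
The first gap $(0,n)$ is due to Simons \cite{Simons}, with the equality case in \cite{CDK,Lawson}.
Peng and Terng \cite{PT} found a second gap, expected to be $(n,2n)$, and Suh and Yang \cite{SY} excluded $(n,\frac{10}{7}n]$.
The case $n=3$ is settled \cite{Chang}.
For nonconstant $|A|^2$ there are pointwise pinching theorems just above $n$ \cite{DX,LXX}.
We know of no result on a gap beyond $2n$ in high dimensions that does not assume the constancy of further curvature functions.

For a long time the known regular area-minimizing hypercones also had isoparametric links.
Cui \cite{Cui} obtained other examples by combining Lawlor's criterion \cite{Lawlor} with Howard's rolling theorem \cite{Howard}.
Zhang \cite{Zhang} then produced many infinite families, by generalizing the construction of Lai and Wei \cite{LW} and transferring closed hypersurfaces from Gaussian spaces \cite{MMP}.
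His links satisfy $|A|^2\leq Cn$ with $n$ large, and they have many different topologies.
This raises the converse question of which structure, if any, all minimal hypersurfaces in this regime must share.

We answer this question when no single principal curvature carries a definite fraction of $|A|^2$.
The integer $g$ then survives without any symmetry or constancy assumption.

Throughout, $x:L^n\to\Sph^{n+1}$ is a closed connected minimal immersion.
Passing to a double cover, we assume that it has a unit normal $\nu$.
Let $\lambda_1,\ldots,\lambda_n$ be the principal curvatures, and set
$$
S=|A|^2,\qquad \Lambda=\max\Bigl\{1,\max_{L,\,i}|\lambda_i|\Bigr\},\qquad \eps=\frac{\Lambda^2}{n}.
$$
Let $\bar S$ be the mean value of $S$, and let $\mu$ be the largest eigenvalue of $\Delta+S$.
By the Gauss equation, $\eps$ is small exactly when $n$ is large and the Ricci curvature of $L$ is at least $(1-o(1))n$.

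\begin{theorem}[Quantization]\label{thm:quant}
For every $K\geq1$ there are constants $c,C>0$, independent of $n$, with the following property.
If $\bar S\leq Kn$ and $\Lambda^2\leq cn$, then there is an integer $g\geq1$ such that
$$
|\bar S-(g-1)n|+|\mu-(g-1)n|\leq C\Lambda^2,
\qquad
\frac1{|L|}\int_L\Bigl(\frac{S-\bar S}{n}\Bigr)^2\leq 4K\eps .
$$
\end{theorem}

We choose $c$ so small that $g$ is unique, and call $g$ the \emph{level} of $L$.
For constant $S$, the theorem excludes each interval between consecutive multiples of $n$ below $Kn$, up to an error $C\Lambda^2$ at its ends.
For the interval $(n,2n)$ and constant $S$, this can also be read off from the integral identity of \cite{PT}.
The higher intervals and the case of nonconstant $S$ appear to be new.

At the two lowest levels the approximate statement becomes exact.

\begin{theorem}[Rigidity of the first two levels]\label{thm:rigid}
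There are absolute constants $c_0,C_0>0$ such that, if $\Lambda^2\leq c_0n$ and
$$
\bar S\leq 2n-C_0\Lambda^2,
$$
then the image of $L$ is an equator or a Clifford hypersurface.
\end{theorem}

Only the mean of $S$ is restricted here.

Now let $L$ be embedded, and let $C(L)\subset\R^{n+2}$ be its cone.
The density of the cone is $\Theta=|L|/|\Sph^n|$.
If the cone is stable, its homogeneous positive Jacobi field of slower decay behaves like $|X|^{-\gamma}$, where $\gamma$ is the smaller root of $\gamma(n-1-\gamma)=\mu$.

\begin{theorem}[Area-minimizing hypercones]\label{thm:cones}
For every $K\geq1$ there are constants $c,C>0$, independent of $n$, with the following property.
Let $L$ be embedded with $\Lambda^2\leq cn$, and assume that $\Theta\leq K$ or $\bar S\leq Kn$.
Then $C(L)$ is area minimizing, and there is an integer $g\geq1$ such that:
\begin{enumerate}
\item[\textup{(a)}] $|\Theta^2-g|+|\gamma+1-g|\leq C\eps$;
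\item[\textup{(b)}] for some spherical harmonic $Y$ of degree $g$, the set $\{Y>0\}$ differs from one side of $L$ by a set of volume at most $C\eps^{1/3}|\Sph^{n+1}|$;
\item[\textup{(c)}] $C(L)$ is a hyperplane if $g=1$, and a quadratic cone if $g=2$.
\end{enumerate}
\end{theorem}

Hence the only singular cones in this class with density below $\sqrt3-C\eps$ are quadratic.
The error for the density in \textup{(a)} has the optimal order.
Indeed, for the Clifford hypersurfaces $\Sph^k\times\Sph^{n-k}$ with $n\to\infty$ we have $\eps\to\frac1k$, while Stirling's formula gives $\Theta^2\to2+\frac1{3k}+O(k^{-2})$.
For $k=1$ the limit is $\frac{2\pi}{e}$, so some restriction on $\Lambda$ is necessary.

The FKM hypersurfaces \cite{FKM} with two large multiplicities have level four.
One might expect the level to obey M\"unzner's restriction, but it does not.

\begin{theorem}[Level eight]\label{thm:eight}
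For every $\delta>0$ and infinitely many $n$, there is a closed embedded minimal hypersurface $L^n\subset\Sph^{n+1}$ with $\Lambda^2\leq\delta n$ and $|S-7n|\leq\delta n$ everywhere.
For small $\delta$, it spans an area-minimizing hypercone with $\Theta^2=8+O(\delta)$.
\end{theorem}

These results do not prove Chern's conjecture.
An interval of length $O(\Lambda^2)$ remains around each multiple of $n$, and we obtain nothing when a principal curvature has order $\sqrt n$.
We also do not know whether levels other than $1,2,4,8$ occur with $\eps\to0$.

Here is the plan.
In \S\ref{sec:conc} we show that $S$ concentrates at its mean.
In \S\ref{sec:tube} we show that the signed distance from $L$ is an approximate eigenfunction on a normal tube, and that the spectrum of the tube is quantized.
Theorems~\ref{thm:rigid} and~\ref{thm:eight} are proved in \S\ref{sec:rigid} and \S\ref{sec:eight}.
The cones are treated in \S\ref{sec:cones}, where we also remove the compactness assumption from the genus bound of \cite{Zhang}.

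\section{Concentration of the scalar curvature}\label{sec:conc}

In this section we assume $\eps\leq\frac18$, and hence $n\geq8$.
Integrals and $L^2$ norms on $L$ are taken with respect to the normalized volume $dm$, of total mass one.
We use the convention $A=-D\nu$.
The coordinate functions $x_a$ and $\nu_a$ satisfy
\begin{equation}\label{eq:basic}
\nabla^2x_a=\nu_aA-x_aI,\qquad \nabla\nu_a=-A\nabla x_a,\qquad \Delta\nu_a=-S\nu_a .
\end{equation}
The Gauss and Codazzi equations give
\begin{equation}\label{eq:GC}
\Ric=(n-1)I-A^2\geq\frac n2,\qquad \dv(A^2)=\frac12\nabla S .
\end{equation}
The second identity is useful because $|A^2|\leq\Lambda\sqrt S$ is much smaller than $\tr A^2=S$.

\subsection{Variance and quadratic form estimates}

The first lemma follows the proof of the almost-Schur lemma of De Lellis and Topping \cite{DT}.

\begin{lemma}[Variance]\label{lem:var}
We have $\int(S-\bar S)^2\leq4\Lambda^2\bar S$.
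\end{lemma}

\begin{proof}
Solve $\Delta\psi=S-\bar S$.
By \eqref{eq:GC} and Bochner's formula,
$$
\|S-\bar S\|^2=-\int\langle\nabla S,\nabla\psi\rangle
=2\int\langle A^2,\nabla^2\psi\rangle
\leq2\Lambda\sqrt{\bar S}\,\|\Delta\psi\| .\qedhere
$$
\end{proof}

We also need to control $S$ on sets of very small measure.
For this we combine \eqref{eq:GC} with the Bakry--\'Emery identity for the Fisher information \cite{BE}.

\begin{lemma}[Quadratic form bound]\label{lem:form}
For every $\varphi\in H^1(L)$,
\begin{equation}\label{eq:form}
\Bigl(\int S\varphi^2\Bigr)^{1/2}\leq\sqrt{\bar S}\,\|\varphi\|+\sqrt{2\eps}\,\|\nabla\varphi\| .
\end{equation}
Consequently $\bar S\leq\mu\leq\bar S/(1-2\eps)$.
\end{lemma}

\begin{proof}
We may assume that $S\not\equiv0$ and, by approximation, that $\varphi$ is smooth and positive with $\|\varphi\|=1$.
Let $\rho=e^{s\Delta}\varphi^2$ and $v=\log\rho$, and set
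$$
M(s)=\int S\rho,\qquad I(s)=\int\rho|\nabla v|^2,\qquad B(s)=\int\rho|\nabla^2v|^2 .
$$
Then $I'=-2B-2\int\rho\Ric(\nabla v,\nabla v)\leq-2B-nI$.
Hence $\int_0^\infty e^{ns}B\,ds\leq\frac12I(0)=2\|\nabla\varphi\|^2$, and the Cauchy--Schwarz inequality gives
$$
\int_0^\infty\sqrt B\,ds\leq\sqrt{\frac2n}\,\|\nabla\varphi\| .
$$
On the other hand, \eqref{eq:GC} and $A^2\geq0$ imply
$$
M'=2\int\langle A^2,\nabla^2\rho\rangle
=2\int\rho\,\langle A^2,\nabla^2v+\nabla v\otimes\nabla v\rangle
\geq-2\Lambda\sqrt{MB}.
$$
Thus $(\sqrt M)'\geq-\Lambda\sqrt B$.
Since $M(s)\to\bar S$ as $s\to\infty$, integration proves \eqref{eq:form}.

Testing with constants gives $\mu\geq\bar S$.
The upper bound for $\mu$ is the maximum of $(\sqrt{\bar S}+\sqrt{2\eps}\,y)^2-y^2$ over $y\geq0$.
\end{proof}

\subsection{The bottom of the Laplace spectrum}

The next lemma is a standard application of Bochner's formula.

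\begin{lemma}\label{lem:low}
If $\varphi$ is orthogonal to the constants and to all $x_a$, then
$\|\nabla\varphi\|^2\geq(2n-4\Lambda^2)\|\varphi\|^2$.
In particular, the first nonzero eigenvalue of $L$ is $n$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the least eigenvalue of $-\Delta$ on this orthogonal complement, with eigenfunction $u$.
Regard $W=\nabla u$ as a map into $\R^{n+2}$.
Its components have mean zero, because $\int\langle\nabla u,\nabla x_a\rangle=n\int ux_a=0$.
Moreover $|DW|^2=|\nabla^2u|^2+|AW|^2+|W|^2$.
The Poincar\'e inequality and Bochner's formula give
$$
\min\{n,\lambda\}\int|W|^2\leq\int|DW|^2=(\lambda-n+2)\int|W|^2+2\int|AW|^2 .
$$
Therefore $\min\{n,\lambda\}\leq\lambda-n+4\Lambda^2$.
Since $4\Lambda^2<n$, the minimum equals $n$, and $\lambda\geq2n-4\Lambda^2$.
\end{proof}

\section{Quantization in the normal tube}\label{sec:tube}

We keep the assumption $\eps\leq\frac18$.
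Normal tubes were used to estimate the first eigenvalue of embedded minimal hypersurfaces in \cite{DSS,Zhao}.
Here the tube need not be embedded, and we use its higher eigenvalues.

\subsection{The Gaussian density of the tube}

Let $r=\frac1{4\Lambda}$ and $T=L\times(-r,r)$.
The map
$$
X:T\longrightarrow\Sph^{n+1},\qquad X(p,t)=\cos t\,x(p)+\sin t\,\nu(p),
$$
is a local diffeomorphism, and we give $T$ the pulled back metric.
After division by $|L|$, its volume element is $e^{-V}dt\,dm$, where
$$
e^{-V}=\prod_i(\cos t-\lambda_i\sin t).
$$
Primes denote derivatives in $t$.
We have $|\nabla t|=1$ and $\Delta t=-V'$.
Moreover $V'=\sum_i\tau_i$, with
$$
\tau_i=\frac{\lambda_i+\tan t}{1-\lambda_i\tan t},\qquad \tau_i'=1+\tau_i^2,\qquad |\tau_i|\leq2\Lambda\quad\text{on }T .
$$
Set $\sigma=S+n$, a function on $L$.
By minimality, $V=V'=0$ and $V''=\sigma$ at $t=0$.
Differentiating $V''=\sum_i(1+\tau_i^2)$ gives $|V'''|\leq4\Lambda V''$ and $|V''''|\leq26\Lambda^2V''$.
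Since $4\Lambda r=1$, it follows that on $T$
\begin{equation}\label{eq:V}
\frac\sigma3\leq V''\leq3\sigma,\qquad |V'''|\leq12\Lambda\sigma,\qquad |V''''|\leq78\Lambda^2\sigma .
\end{equation}
In particular $tV'\geq\frac13\sigma t^2$ and $V\geq\frac16\sigma t^2$.

\begin{lemma}[Fiber integrals]\label{lem:fiber}
For $j=0,2$ and at every point of $L$,
$$
\int_{-r}^rt^je^{-V}dt=\sqrt{2\pi}\,\sigma^{-\frac{j+1}2}\bigl(1+O(\eps)\bigr),
$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
Let $s=\sqrt\sigma\,t$ and $\eta=\Lambda/\sqrt\sigma\leq\sqrt\eps$, and write $V=\frac{s^2}2+R(s)$.
By \eqref{eq:V}, $R(s)=O(\eta|s|^3)$ and $R(s)+R(-s)=O(\eta^2s^4)$.
Since $V\geq\frac{s^2}6$, Taylor's formula gives
$$
e^{-V}=e^{-s^2/2}(1-R)+O(R^2e^{-s^2/6}).
$$
We integrate over the symmetric interval $|s|\leq\frac1{4\eta}$.
The odd part of $R$ cancels, and the omitted Gaussian tail is $O(\eta^2)$.
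\end{proof}

From now on we assume $\bar S\leq Kn$, and constants may depend on $K$.
Let $E=\bar S+n$ be the mean of $\sigma$.
By Lemma~\ref{lem:var}, $\int(\sigma-E)^2\leq4K\eps n^2$.
Since $\sigma\geq n$ and $E\leq(K+1)n$, Taylor expansion at $E$ gives
\begin{equation}\label{eq:moments}
\int_L\sigma^{-a}=E^{-a}\bigl(1+O(\eps)\bigr),\qquad a=\frac12,\frac32 .
\end{equation}
Fix a cutoff $\chi=\chi(t)$ with values in $[0,1]$, equal to $1$ for $|t|\leq\frac r2$ and to $0$ for $|t|\geq\frac{3r}4$.
We may assume $|\chi'|\leq Cr^{-1}$ and $|\chi''|\leq Cr^{-2}$.

\begin{lemma}[An approximate eigenfunction]\label{lem:quasi}
The function $F=t\chi(t)$ on $T$ satisfies
$$
\|\nabla F\|^2=\bigl(E+O(\eps n)\bigr)\|F\|^2,\qquad
\|\Delta F+EF\|^2\leq C\eps n^2\|F\|^2 .
$$
\end{lemma}

\begin{proof}
We have $F=t$ unless $\Lambda|t|\geq\frac18$.
Thus $F^2=t^2+O(\Lambda^2t^4)$ and $|\nabla F|^2=1+O(\Lambda^2t^2)$.
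Lemma~\ref{lem:fiber}, the bound $V\geq\frac16\sigma t^2$ and \eqref{eq:moments} give
$$
\|F\|^2=\sqrt{2\pi}\,E^{-\frac32}\bigl(1+O(\eps)\bigr),\qquad
\|\nabla F\|^2=\sqrt{2\pi}\,E^{-\frac12}\bigl(1+O(\eps)\bigr).
$$
Next, $\Delta F=F''-V'F'$, and we claim that
$$
|\Delta F+EF|\leq|\sigma-E||t|+C\Lambda\sigma t^2 .
$$
For $|t|\leq\frac r2$ this follows from $|V'-\sigma t|\leq6\Lambda\sigma t^2$.
For $|t|\geq\frac r2$ the left side is at most $C(\Lambda+\sigma|t|)\leq C\Lambda\sigma t^2$, since $\Lambda^2\leq\sigma$.
Squaring and integrating, we obtain
$$
\|\Delta F+EF\|^2\leq C\int_L\Bigl((\sigma-E)^2\sigma^{-\frac32}+\Lambda^2\sigma^{-\frac12}\Bigr)\leq C\eps\sqrt n .\qedhere
$$
\end{proof}

\subsection{The Dirichlet spectrum of the tube}

If $L$ is embedded, $F$ can be compared directly with spherical harmonics.
For immersions we need a substitute.
Differentiating a homogeneous harmonic function lowers its degree by one.
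We show that this process is consistent with the positivity of norms only when the degree is almost an integer.

\begin{proposition}\label{prop:spectrum}
For every $K'\geq1$ there is $C=C(K')$ such that each Dirichlet eigenvalue $\lambda\leq K'n$ of $T$ satisfies $\dist(\lambda,n\Z)\leq C\Lambda^2$.
\end{proposition}

\begin{proof}
Let $u$ be an eigenfunction with $\int_Tu^2=1$.
We first show that $u$ is concentrated near $L$.
For $\varphi\in H^1_0(T)$, integration by parts gives
$$
\frac n3\int t^2\varphi^2\leq-\int t\varphi^2\Delta t=\int\bigl(\varphi^2+2t\varphi\varphi'\bigr).
$$
Hence $n\int t^2\varphi^2\leq6\int\varphi^2+\frac{36}n\int|\nabla\varphi|^2$.
We apply this to $\varphi=u$ and then to $\varphi=tu$, using $\int|\nabla(tu)|^2=\lambda\int t^2u^2+1$.
The result is $\int(nt^2)^2u^2\leq C$.
Since $nr^2=\frac1{16\eps}$,
\begin{equation}\label{eq:tail}
\int_{|t|\geq r/4}u^2\leq C\eps^2 .
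\end{equation}

Write $\lambda=j(j+n)$ with a real number $0<j\leq K'$, and let $\ell=\lfloor j\rfloor+1$.
Locally $T$ is an open subset of $\Sph^{n+1}$, and the extension of $u$ that is homogeneous of degree $j$ is harmonic in $\R^{n+2}$.
Its Euclidean derivatives of order $k$ are harmonic and homogeneous of degree $j-k$.
Their restrictions form globally defined vector-valued functions $u_k$ on $T$, given componentwise by
$$
u_0=u,\qquad u_{k+1}=\nabla u_k+(j-k)u_kX .
$$
They satisfy
\begin{equation}\label{eq:ladder}
\Delta u_k=-(j-k)(j-k+n)u_k,\qquad |u_{k+1}|^2=|\nabla u_k|^2+(j-k)^2|u_k|^2 .
\end{equation}

For $0\leq k\leq\ell+1$, consider the nested shells
$$
\Sigma_k=\Bigl\{\frac r4+\frac{kr}{4(\ell+1)}<|t|<r-\frac{kr}{4(\ell+1)}\Bigr\}.
$$
The last one contains the set where $\chi'\neq0$.
We use Caccioppoli's inequality for \eqref{eq:ladder}, with cutoffs that depend only on $t$.
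Since $r^{-2}\leq2n$, it bounds the integral of $|u_{k+1}|^2$ over $\Sigma_{k+1}$ by $Cn\int_{\Sigma_k}|u_k|^2$.
Starting from \eqref{eq:tail}, we obtain
\begin{equation}\label{eq:shell}
\int_{\Sigma_k}|u_k|^2\leq Cn^k\eps^2,\qquad 0\leq k\leq\ell+1 .
\end{equation}

Set $N_k=n^{-k}\int\chi^2|u_k|^2$, so that $N_0=1+O(\eps^2)$.
Multiply the equation for $u_k$ by $\chi^2u_k$ and integrate.
By \eqref{eq:shell}, the term containing $\nabla\chi$ is $O(n^{k+1}\eps^2)$.
Therefore, for $0\leq k\leq\ell$,
$$
N_{k+1}=a_kN_k+O(\eps^2),\qquad a_k=(j-k)\Bigl(1+\frac{2(j-k)}n\Bigr).
$$
It follows that $0\leq N_{\ell+1}=a_0a_1\cdots a_\ell+O(\eps^2)$.

Let $\theta=j-\lfloor j\rfloor$.
We have $a_k\geq1$ for $k\leq\ell-2$, while $a_{\ell-1}\geq\theta$ and $a_\ell\leq-\frac12(1-\theta)$.
Hence $\theta(1-\theta)\leq C\eps^2$.
Since $\lambda=jn+j^2$ and $\Lambda\geq1$, we conclude that
$$
\dist(\lambda,n\Z)\leq C\eps^2n+K'^2\leq C\Lambda^2 .\qedhere
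$$
\end{proof}

\subsection{Proof of Theorem~\ref{thm:quant}}

Let $\omega$ be the spectral probability measure of $F/\|F\|$ for the Dirichlet Laplacian of $T$.
Lemma~\ref{lem:quasi} states that
\begin{equation}\label{eq:omega}
\Bigl|\int(\lambda-E)\,d\omega\Bigr|\leq C\Lambda^2,\qquad
\int(\lambda-E)^2d\omega\leq C\Lambda^2n .
\end{equation}
Let $g\geq1$ be an integer nearest to $E/n$.
Apply Proposition~\ref{prop:spectrum} with $K'=K+3$, and take $c$ small.
Then every eigenvalue satisfies either $|\lambda-gn|\leq C\Lambda^2$ or $|\lambda-gn|\geq\frac34n$.
In the second case $|\lambda-E|\geq\frac n4$, so that $|\lambda-gn|\leq3|\lambda-E|\leq\frac{12}n(\lambda-E)^2$.
Thus \eqref{eq:omega} gives
$$
|E-gn|\leq\int|\lambda-gn|\,d\omega+\Bigl|\int(\lambda-E)\,d\omega\Bigr|\leq C\Lambda^2 .
$$
This is the estimate for $\bar S=E-n$.
The estimates for $\mu$ and for the variance follow from Lemmas~\ref{lem:form} and~\ref{lem:var}.
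\qed

\section{Rigidity of the first two levels}\label{sec:rigid}

We prove Theorem~\ref{thm:rigid}.
We first show that the quadratic form
$$
Q(\varphi)=\int_L\bigl(|\nabla\varphi|^2-S\varphi^2\bigr)
$$
has exactly one negative direction.
We then test it with the functions $|A|x_a$.
Products of coordinate functions with the first eigenfunction were used in a similar way by Perdomo \cite{Perdomo}.

Assume that $L$ is not totally geodesic.
Let $C_0$ exceed the constant of Theorem~\ref{thm:quant} for $K=2$.
Then the level is at most two, and hence $\bar S\leq\frac32n$ if $c_0$ is small.
We use Simons' identity \cite{Simons}
\begin{equation}\label{eq:simons}
\tfrac12\Delta S=|\nabla A|^2+S(n-S).
\end{equation}
Together with Lemma~\ref{lem:var}, it gives $n\bar S+\int|\nabla A|^2=\int S^2\leq\bar S^2+4\Lambda^2\bar S$.
Therefore
\begin{equation}\label{eq:rough}
\bar S\geq n-4\Lambda^2\geq\frac n2,\qquad \int|\nabla A|^2\leq3n^2 .
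\end{equation}

\subsection{The index of the quadratic form}

\begin{lemma}\label{lem:lorentz}
If $c_0$ is small, then $Q$ has index one.
In particular, $Q(\varphi)Q(\psi)\leq Q(\varphi,\psi)^2$ whenever $Q(\varphi)<0$.
\end{lemma}

\begin{proof}
Let $\varphi\neq0$ be orthogonal to the constants and to all $x_a$.
By Lemmas~\ref{lem:form} and~\ref{lem:low},
$$
\Bigl(\int S\varphi^2\Bigr)^{1/2}\leq\Biggl(\sqrt{\frac{3}{4-8\eps}}+\sqrt{2\eps}\Biggr)\|\nabla\varphi\|<\|\nabla\varphi\| .
$$
Hence $-\Delta-S$ has at most $n+3$ nonpositive eigenvalues.
One of them is $-\mu<0$, and the $n+2$ functions $\nu_a$ lie in the kernel.

These functions are linearly independent.
Otherwise $\langle\nu,e\rangle\equiv0$ for some $e\neq0$, and $u=\langle x,e\rangle$ is a nonconstant solution of $\nabla^2u=-uI$.
By Obata's theorem $L$ is then a unit sphere, and the Gauss equation gives $S\equiv0$.

Thus there is exactly one negative eigenvalue.
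The last assertion holds because $Q\geq0$ on the $Q$-orthogonal complement of $\varphi$.
\end{proof}

\subsection{The barycenter of the curvature}

Let
$$
z=|\nabla A|^2-\bigl|\nabla|A|\bigr|^2,\qquad Z=\int z .
$$
The Kato inequality $|\nabla A|^2\geq(1+\frac2n)|\nabla|A||^2$ of \cite{SSY} gives $z\geq0$ and
\begin{equation}\label{eq:kato}
Z\leq\int|\nabla A|^2\leq nZ .
\end{equation}

\begin{lemma}\label{lem:bary}
We have $n\bigl|\int Sx\bigr|\leq20\Lambda^2\sqrt Z$.
\end{lemma}

\begin{proof}
Let $f_3=\tr A^3$.
By \eqref{eq:basic} and \eqref{eq:GC},
$$
n\int Sx_a=\int\langle\nabla S,\nabla x_a\rangle=-2\int\langle A^2,\nabla^2x_a\rangle=2\int Sx_a-2\int f_3\nu_a .
$$
Thus $(n-2)\int Sx=-2\int f_3\nu$.

The function $h=f_3/|A|$, extended by zero where $A=0$, is Lipschitz.
It satisfies $|h|\leq\Lambda|A|$ and $|\nabla h|\leq4\Lambda|\nabla A|$.
Choose a constant $b$ such that $\psi=h-b|A|$ has mean zero.
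Then $|b|\leq\Lambda$, so $|\nabla\psi|\leq5\Lambda|\nabla A|$.
Lemma~\ref{lem:low} and \eqref{eq:kato} give $\|\psi\|\leq5\Lambda\sqrt Z$.

For a unit vector $e$, let $\nu_e=\langle\nu,e\rangle$.
By \eqref{eq:basic}, $\int S\nu_e=0$ and $\int S\nu_e^2=\int|\nabla\nu_e|^2\leq\Lambda^2$.
Consequently
$$
\Bigl|\int f_3\nu_e\Bigr|=\Bigl|\int\psi|A|\nu_e\Bigr|\leq5\Lambda^2\sqrt Z ,
$$
and the lemma follows from $\frac{2n}{n-2}\leq4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $\varphi=|A|$.
For a smooth function $\eta$, \eqref{eq:simons} gives
$$
Q(\varphi,\eta\varphi)=-\int\eta\,(nS+z).
$$
In particular $Q(\varphi)=-(n\bar S+Z)<0$.
Since $|x|=1$ and $|\nabla x|^2=n$, we also have
$$
\sum_aQ(x_a\varphi)=Q(\varphi)+n\bar S=-Z .
$$
Apply Lemma~\ref{lem:lorentz} with $\psi=x_a\varphi$ and sum over $a$.
By Lemma~\ref{lem:bary},
$$
Z(n\bar S+Z)\leq\Bigl|\int(nS+z)x\Bigr|^2\leq\bigl(20\Lambda^2\sqrt Z+Z\bigr)^2 .
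$$
If $Z>0$, then $n\bar S\leq400\Lambda^4+40\Lambda^2\sqrt Z$.
By \eqref{eq:rough} and \eqref{eq:kato}, this implies $\frac12\leq400\eps^2+70\eps$, which is false for small $c_0$.
Hence $Z=0$ and $\nabla A=0$.
Now \eqref{eq:simons} gives $S\equiv n$, and the image of $L$ is a Clifford hypersurface by \cite{CDK,Lawson}.
\end{proof}

\section{Hypersurfaces of level eight}\label{sec:eight}

We prove Theorem~\ref{thm:eight} by composing two Clifford maps.
Such compositions appear in \cite{Radeschi,CuiLA}.
The perturbation of a round Gaussian sphere used below is the transfer method of \cite{MMP,Zhang}.

Fix an integer $k\geq2$.
Let $B_1,\ldots,B_k$ be a symmetric Clifford system on $\R^M$, and let $P_1,\ldots,P_M$ be one on $\R^{2N}$.
Taking direct sums, we may let $M\to\infty$ and $N/M\to\infty$.
Set $n=2N-2$, and define functions on $\Sph^{n+1}\subset\R^{2N}$ by
$$
p=(\langle P_aX,X\rangle)_{a=1}^M,\qquad \rho=|p|^2,\qquad q_i=\langle B_ip,p\rangle .
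$$
The Clifford relations give $\langle\nabla p_a,\nabla p_b\rangle=4(\delta_{ab}-p_ap_b)$ and $\Delta p_a=-4Np_a$.
With $\rho_*=\frac M{N+1}$, the chain rule yields
\begin{gather*}
|\nabla\rho|^2=16\rho(1-\rho),\qquad
\langle\nabla\rho,\nabla q_i\rangle=16q_i(1-\rho),\\
\langle\nabla q_i,\nabla q_j\rangle=16(\rho\delta_{ij}-q_iq_j),\qquad
\Delta(\rho-\rho_*,q)=-8(N+1)(\rho-\rho_*,q).
\end{gather*}
Consider the map $y=\frac14\sqrt{n/\rho_*}\,(\rho-\rho_*,q)$ into $\R^{k+1}$.
Then
\begin{equation}\label{eq:closure}
\langle\nabla y_i,\nabla y_j\rangle=n\,a^{ij}(y),\qquad \Delta y=-(4n+16)y .
\end{equation}
Since $\rho_*\to0$ and $n\rho_*\to\infty$, the coefficients $a^{ij}$ converge smoothly to $\delta_{ij}$ on compact sets.
For $N>M$ and $M>2k$, both Clifford maps send the unit sphere onto the closed unit ball \cite{FKM}.
Hence, for large parameters, $y$ is a submersion over any fixed ball.

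Let $\Gamma\subset\R^{k+1}$ be a closed hypersurface with outward normal $\eta$.
By \eqref{eq:closure}, the divergence of the unit normal of $y^{-1}(\Gamma)$ is $\sqrt n$ times a function on $\Gamma$.
The operator giving this function converges smoothly to $\dv_\Gamma\eta-4\langle y,\eta\rangle$.
The limit vanishes on the sphere of radius $R=\frac{\sqrt k}2$, and its linearization there is $-(\Delta+8)$.
The eigenvalues of $-\Delta$ on that sphere are $0,4,8+\frac8k,\ldots$, so the linearization is invertible.
The implicit function theorem provides hypersurfaces $\Gamma$, converging smoothly to the sphere, for which $L=y^{-1}(\Gamma)$ is minimal.
Each $L$ is closed and embedded, and it is connected by Frankel's theorem.

Let $d$ be the signed distance from $\Gamma$ in the metric with inverse $(a^{ij})$.
For large parameters it is smooth on $\{|d|\leq\frac R2\}$.
By \eqref{eq:closure}, the function $t=d(y)/\sqrt n$ satisfies $|\nabla t|=1$ and vanishes on $L$.
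Thus $L$ has no focal point within distance $\frac R{2\sqrt n}$, and $\Lambda^2\leq\frac{16n}k$.
Moreover,
$$
\frac{\Delta t}{\sqrt n}\longrightarrow\frac k{R+d}-4(R+d)
$$
smoothly in $y$.
Since $S+n=-\partial_t\Delta t$ on $L$, it follows that $\frac{S+n}n\to\frac k{R^2}+4=8$ uniformly.
Taking $k\geq16/\delta$ proves the first assertion of Theorem~\ref{thm:eight}.
The second follows from Theorem~\ref{thm:cones}, whose integer $g$ is the level of $L$.
\qed

\section{Area-minimizing cones}\label{sec:cones}

We use two known results about a closed embedded minimal hypersurface $L^n\subset\Sph^{n+1}$.
By Howard's rolling theorem \cite{Howard}, its normal exponential map is injective up to the distance $\operatorname{arccot}(\max|\lambda_i|)$.
In particular $X$ embeds the tube $T$.
By Lawlor's criterion \cite{Lawlor}, in the form of \cite[Proposition~1]{Cui}, the cone $C(L)$ is area minimizing if $n+1\geq12$ and $\max S\leq\frac18(n+1)^2$.

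\subsection{Proof of Theorem~\ref{thm:cones}}

We have $S\leq n\Lambda^2\leq cn^2$ and $n\geq\frac1c$.
Hence the cone is area minimizing when $c$ is small.

Every point of the sphere lies on a normal geodesic from $L$, no later than its first focal point.
The function $V$ is convex up to that point.
By \eqref{eq:V}, the part of a fiber with $|t|\geq r$ therefore contributes at most
$$
\frac6{\sigma r}\,e^{-\sigma r^2/6}\leq C\eps\,\sigma^{-\frac12}
$$
to the integral of $e^{-V}$.
Since $T$ is embedded, Lemma~\ref{lem:fiber} gives
$$
|\Sph^{n+1}|=\sqrt{2\pi}\,|L|\bigl(1+O(\eps)\bigr)\int_L\sigma^{-\frac12}dm .
$$
The same formula holds for the equator, where $\sigma=n$.
Dividing the two, we obtain
\begin{equation}\label{eq:density}
\frac1\Theta=\bigl(1+O(\eps)\bigr)\int_L\sqrt{\frac n\sigma}\,dm ,
\end{equation}
with an absolute implied constant.

By Lemma~\ref{lem:var}, the set $\{\sigma<\frac E2\}$ has measure at most $16\Lambda^2/E\leq2n/E$.
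Hence the integral in \eqref{eq:density} is at most $4\sqrt{n/E}$, and $E\leq C\Theta^2n$.
After changing $K$, we may thus assume $\bar S\leq Kn$.
Let $g$ be the level of $L$.

By \eqref{eq:density}, \eqref{eq:moments} and Theorem~\ref{thm:quant},
$$
\Theta^2=\frac En\bigl(1+O(\eps)\bigr)=g+O(\eps).
$$
Since $\mu\leq Cn$, we also have $\gamma=\frac\mu n+O(\frac1n)=g-1+O(\eps)$.
This proves \textup{(a)}.

For \textup{(b)}, extend $F$ by zero to $\Sph^{n+1}$, and normalize the volume of the sphere to one.
Then $\|F\|^2\leq\frac Cn$.
The eigenvalues $j(j+n)$ with $j\neq g$ are at distance at least $\frac n2$ from $E$.
By Lemma~\ref{lem:quasi}, the projection $Y$ of $F$ onto the spherical harmonics of degree $g$ satisfies
$$
\|F-Y\|^2\leq\frac{C\eps}n .
$$
The tube $\{|t|\leq\frac r2\}$ omits a set of measure at most $C\eps$, and $F=t$ on it.
For $\delta>0$, the set $\{|t|\leq\delta/\sqrt n\}$ has measure at most $C\delta$.
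The set $\{|F-Y|\geq\delta/\sqrt n\}$ has measure at most $C\eps\delta^{-2}$.
Outside these three sets, $Y$ has the sign of $t$.
Taking $\delta=\eps^{1/3}$ proves \textup{(b)}.

Finally, if $g\leq2$, then $\bar S\leq n+C\Lambda^2\leq2n-C_0\Lambda^2$.
Theorem~\ref{thm:rigid} shows that $L$ is an equator or a Clifford hypersurface.
These have levels one and two, respectively, which proves \textup{(c)}.
\qed

\subsection{The first Betti number at fixed dimension}

Zhang \cite{Zhang} constructed minimizing cones over $\Sigma_h\times\Sph^d$, where $\Sigma_h$ is a surface of large odd genus $h$ and $d$ is large in terms of $h$.
For fixed $d$, he bounded $h$ under the assumption that the profile surface stays in a fixed compact set.
A standard Bochner argument removes this assumption and applies to all regular minimizing hypercones.

\begin{proposition}\label{prop:betti}
If a closed embedded hypersurface $L^n\subset\Sph^{n+1}$, $n\geq2$, spans an area-minimizing cone, then $b_1(L)\leq C(n)$.
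\end{proposition}

\begin{proof}
Stability of the cone gives $\mu\leq\frac14(n-1)^2$.
Let $\alpha$ be a harmonic $1$-form.
Since $\tr A=0$, we have $|A\alpha|^2\leq\frac{n-1}nS|\alpha|^2$.
By Bochner's formula and Kato's inequality,
$$
\int|\nabla\alpha|^2\leq\frac{n-1}n\int S|\alpha|^2
\leq\frac{n-1}n\Bigl(\int|\nabla\alpha|^2+\frac{(n-1)^2}4\int|\alpha|^2\Bigr).
$$
Thus $\nabla^*\nabla$ has at least $b_1(L)$ eigenvalues not exceeding $\kappa=\frac14(n-1)^3$.
The trace of its heat semigroup is at most $n$ times the scalar one \cite{HSU}.
On the diagonal, the scalar heat kernel of a closed minimal submanifold of a unit sphere is bounded by the corresponding value $H_n(s)$ for $\Sph^n$ \cite{CLY}.
Taking $s=\kappa^{-1}$, we obtain $b_1(L)\leq e\,n\,|L|\,H_n(\kappa^{-1})$.
Comparison of the truncated cone with the smaller side of $L$ gives $|L|\leq\frac{n+1}2|\Sph^{n+1}|$.
\end{proof}

We do not know whether the higher Betti numbers of such links are bounded in each dimension.

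\begin{thebibliography}{99}

\bibitem{BE} D. Bakry and M. \'Emery, \emph{Diffusions hypercontractives}, S\'eminaire de Probabilit\'es XIX, Lecture Notes in Math. 1123, Springer, 1985, 177--206.

\bibitem{Chang} S. Chang, \emph{On minimal hypersurfaces with constant scalar curvatures in $S^4$}, J. Differential Geom. 37 (1993), 523--534.

\bibitem{CLY} S.-Y. Cheng, P. Li and S.-T. Yau, \emph{Heat equations on minimal submanifolds and their applications}, Amer. J. Math. 106 (1984), 1033--1065.

\bibitem{CDK} S.-S. Chern, M. do Carmo and S. Kobayashi, \emph{Minimal submanifolds of a sphere with second fundamental form of constant length}, Functional Analysis and Related Fields, Springer, 1970, 59--75.

\bibitem{CuiLA} H. Cui, \emph{Laplacian algebras and subcalibrations for minimal hypercones}, arXiv:2609.17217.

\bibitem{Cui} H. Cui, \emph{Lawlor's curvature criterion and topologically trivial area-minimizing hypercones of Hsiang type}, arXiv:2610.31341.

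\bibitem{DT} C. De Lellis and P. Topping, \emph{Almost-Schur lemma}, Calc. Var. Partial Differential Equations 43 (2012), 347--354.

\bibitem{DX} Q. Ding and Y. L. Xin, \emph{On Chern's problem for rigidity of minimal hypersurfaces in the spheres}, Adv. Math. 227 (2011), 131--145.

\bibitem{DSS} J. Duncan, Y. Sire and J. Spruck, \emph{An improved eigenvalue estimate for embedded minimal hypersurfaces in the sphere}, Int. Math. Res. Not. (2024).

\bibitem{FKM} D. Ferus, H. Karcher and H.-F. M\"unzner, \emph{Cliffordalgebren und neue isoparametrische Hyperfl\"achen}, Math. Z. 177 (1981), 479--502.

\bibitem{HSU} H. Hess, R. Schrader and D. Uhlenbrock, \emph{Kato's inequality and the spectral distribution of Laplacians on compact Riemannian manifolds}, J. Differential Geom. 15 (1980), 27--37.

\bibitem{Howard} R. Howard, \emph{Blaschke's rolling theorem for manifolds with boundary}, Manuscripta Math. 99 (1999), 471--483.

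\bibitem{LW} J. Lai and G. Wei, \emph{Minimal hypersurfaces in spheres generated by isoparametric foliations}, arXiv:2603.03676.

\bibitem{Lawlor} G. Lawlor, \emph{A sufficient criterion for a cone to be area-minimizing}, Mem. Amer. Math. Soc. 91 (1991), no.~446.

\bibitem{Lawson} H. B. Lawson, \emph{Local rigidity theorems for minimal hypersurfaces}, Ann. of Math. 89 (1969), 187--197.

\bibitem{LXX} L. Lei, H. Xu and Z. Xu, \emph{On Chern's conjecture for minimal hypersurfaces in spheres}, arXiv:1712.01175.

\bibitem{Munzner} H.-F. M\"unzner, \emph{Isoparametrische Hyperfl\"achen in Sph\"aren I, II}, Math. Ann. 251 (1980), 57--71; 256 (1981), 215--232.

\bibitem{PT} C.-K. Peng and C.-L. Terng, \emph{Minimal hypersurfaces of spheres with constant scalar curvature}, Seminar on Minimal Submanifolds, Ann. of Math. Stud. 103, 1983, 177--198.

\bibitem{Perdomo} O. Perdomo, \emph{Low index minimal hypersurfaces of spheres}, Asian J. Math. 5 (2001), 741--749.

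\bibitem{Radeschi} M. Radeschi, \emph{Clifford algebras and new singular Riemannian foliations in spheres}, Geom. Funct. Anal. 24 (2014), 1660--1682.

\bibitem{SSY} R. Schoen, L. Simon and S.-T. Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. 134 (1975), 275--288.

\bibitem{Simons} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968), 62--105.

\bibitem{SY} Y. J. Suh and H. Y. Yang, \emph{The scalar curvature of minimal hypersurfaces in a unit sphere}, Commun. Contemp. Math. 9 (2007), 183--200.

\bibitem{MMP} Y. Zhang, \emph{Minimal products via weighted spheres}, arXiv:2609.24886.

\bibitem{Zhang} Y. Zhang, \emph{A generalized Lai--Wei construction and new families of area-minimizing hypercones}, arXiv:2611.05149.

\bibitem{Zhao} Y. Zhao, \emph{The first eigenvalue of embedded minimal hypersurfaces in the unit sphere}, arXiv:2603.20890.

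\end{thebibliography}

\end{document}
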